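\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{Def}{Definition}[section]
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Theorem}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Remark}[Def]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title[Wave equations with random coefficients]{$L^p$ estimates for wave equations with random $C^{3/2+\varepsilon}$ coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The half wave group of a smooth elliptic operator loses $s_p:=(d-1)|\frac1p-\frac12|$ derivatives on $L^p$, and satisfies the Strichartz estimates. For general coefficients, the latter are false in every H\"older class below $C^{1,1}$. We show that random coefficients need half a derivative less. Let $L=-\dv(A\nabla)$ on $\T^d$, $d\geq2$, where $A$ is a smooth function of a random Fourier series of H\"older regularity $r$. If $r>\frac32$ then, almost surely, $(I+L)^{-\frac{s_p}{2}}\exp(it\sqrt L)$ is bounded on $L^p$ for all $1<p<\infty$, and the Strichartz estimates hold without loss. No algebraic structure or curvature bound is assumed. The value $\frac32$ is the exact threshold for the Strichartz estimates: for isotropic log-normal coefficients with $1<r<\frac32$, they fail almost surely. The proof adds the frequencies of $A$ one dyadic block at a time. Low frequencies keep the geodesic flow Lipschitz, and high frequencies scatter only a small part of the wave.
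\end{abstract}

\maketitle

\section{Introduction}

The fixed time $L^p$ theory of the wave equation begins with Peral \cite{Peral} and Miyachi \cite{Miyachi}, who found that $\exp(it\sqrt{-\Delta})$ loses exactly $s_p:=(d-1)|\frac1p-\frac12|$ derivatives on $L^p(\R^d)$. Seeger, Sogge, and Stein \cite{sss} obtained the same exponent for smooth variable coefficients. For rough coefficients, the general theory stops at two derivatives. Hassell and Rozendaal \cite{HR} proved the Peral--Miyachi estimate for $C^{1,1}$ coefficients when $s_p<1$; see also \cite{LRS}, and \cite{RS} for local smoothing. Strichartz estimates hold for $C^{1,1}$ coefficients by the work of Smith \cite{Smith} and Tataru \cite{Tataru}. For $C^r$ coefficients with $r<2$, the $L^q_tL^p_x$ estimate loses $\frac1q\cdot\frac{2-r}{2+r}$ additional derivatives, and this loss does occur \cite{SS,ST}. The lossless results for rougher time independent coefficients rely on additional structure. Chen and Smith \cite{CS} assume bounded curvature. Frey and Portal \cite{FP} prove the Peral--Miyachi estimate for sums of commuting one dimensional operators with Lipschitz coefficients, and Strichartz estimates for this class are proven in \cite{FS,FM}.

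This leaves open whether the obstruction below $C^{1,1}$ is present in a typical rough medium. In this paper we show that it is absent down to the regularity $C^{3/2}$. We consider
$$
L=-\dv(A\nabla)\ \text{ on }\T^d,\qquad A(x)=F(x,G(x)),
$$
where $d\geq 2$, $F$ is any smooth function with values in the positive definite matrices, and $G$ is a Fourier series with independent subgaussian coefficients of size $O(|n|^{-r-d/2})$. The basic example is the log-normal medium $A=e^{2G}I$, with $G$ the Gaussian field of covariance $(I-\Delta)^{-r-d/2}$. This $A$ belongs to $C^{r'}$ for $r'<r$, and is nowhere $C^{r'}$ for $r'>r$. For $r>\frac32$, we prove in Theorem \ref{thm:main} that, almost surely,
\begin{equation}\label{eq:PM}
(I+L)^{-\frac{s_p}{2}}\exp(it\sqrt L)\in B(L^p(\T^d))\qquad\forall p\in(1,\infty)\quad\forall t\in\R,
\end{equation}
and
\begin{equation}\label{eq:Str}
\|\exp(it\sqrt L)f\|_{L^q([-1,1];L^p)}\lesssim\|(I+L)^{\frac\sigma2}f\|_2,\qquad \sigma=d\Big(\frac12-\frac1p\Big)-\frac1q,
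\end{equation}
for all admissible pairs, that is, whenever $q\geq2$, $2\leq p<\infty$ and $\frac2q+\frac{d-1}p\leq\frac{d-1}2$. A pair is called sharp if the last inequality is an equality. In Theorem \ref{thm:sharp} we prove a converse. For the log-normal medium with $1<r<\frac32$, almost surely \eqref{eq:Str} fails for every sharp admissible pair other than $(\infty,2)$.

The gain comes from square root cancellation. The block of $G$ at frequency $\nu$ has size $\nu^{-r}$, but its integral along an independent curve has size $\nu^{-r-1/2}$. Geodesics are not independent of $G$, so we compare each of them, for each $\nu$, with a geodesic of the blocks below $\nu$. This shows that the curvature, although unbounded, has bounded integrals along all geodesics. A wave of frequency $\lambda$ then has a geometric optics description, once the coefficients are truncated slightly below frequency $\lambda^{1/2}$. The discarded part is too large to be a bounded perturbation, as it is in the $C^{1,1}$ theory. However, its time integral in the interaction picture is a random matrix of small norm, so that the Born series converges. The part of a spherical wave scattered by frequencies $\nu\geq\lambda^{1/2}$ stays in a shell of thickness about $(\nu/\lambda)^2$. This converts $L^2$ bounds into $L^1$ bounds in every dimension.

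Several ingredients come from earlier work. The truncation at $\lambda^{1/2}$ and the wave packets are those of \cite{sss,Smith}. Integrating curvature along geodesics is central to the theory of quasilinear waves \cite{KR,ST2}, where the cancellation comes from the equation. Averaging along curves underlies regularisation by noise \cite{CG}. Bringmann \cite{Br} used the independence of successive frequency blocks for nonlinear waves with random data. Black, Drogin, and Hern\'andez \cite{BDH} used the noncommutative Khintchine inequality and Gaussian integration by parts for the Anderson model. Our counterexample places the waveguide of \cite{SS} inside the random medium. The value $\frac32$ also agrees with the formal Rytov theory of scintillation \cite{Tat}.

Section \ref{sec:prelim} fixes the setting. In Section \ref{sec:flow} we estimate the geodesic flow. The wave group of the truncated coefficients is constructed in Section \ref{sec:trunc}, and its action on wave packets is described in Section \ref{sec:packets}. In Section \ref{sec:high} we restore the high frequencies. Estimates \eqref{eq:PM} and \eqref{eq:Str} are proven in Section \ref{sec:wave}, and the converse in Section \ref{sec:sharp}.

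The converse concerns \eqref{eq:Str} only. We expect \eqref{eq:PM} to fail as well for the log-normal medium with $r<\frac32$ and $p\neq2$, but do not prove this. We also leave open the case $r=\frac32$, and whether \eqref{eq:Str} survives below $\frac32$ with an arbitrarily small loss.

\section{Preliminaries}\label{sec:prelim}

Let $\T^d=(\R/2\pi\Z)^d$, $d\geq2$, and $e_n(x)=\cos(n\cdot x)+\sin(n\cdot x)$ for $n\in\Z^d$.

\begin{Def}\label{def:field}
A random field of regularity $r$ is a series $G=\sum_nc_ng_ne_n$, where the $c_n$ are real numbers with $|c_n|\lesssim\langle n\rangle^{-r-d/2}$, and the $g_n$ are independent real random variables with $\E e^{\theta g_n}\leq e^{\theta^2/2}$ for all $\theta\in\R$. We also allow vector valued fields with finitely many independent components of this form. We write $G_0$ for the sum over $|n|\leq1$, and $G_j$ for the sum over $2^{j-1}<|n|\leq2^j$.
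\end{Def}

Throughout, $F(x,g)$ is smooth, with values in the real symmetric positive definite matrices, and $A(x)=F(x,G(x))$. We write $L_B=-\dv(B\nabla)$ and $L=L_A$. The proofs are written for scalar $G$. In the vector valued case, one sums over the components wherever a derivative in $g$ occurs.

We use the noncommutative Khintchine inequality in the following form \cite[Corollary 3.7]{Tropp}.

\begin{Theorem}(Tropp)
If $Y_n$ are finitely many self-adjoint $N\times N$ matrices, then
$$
\Prob\Big(\Big\|\sum g_nY_n\Big\|>u\Big\|\sum Y_n^2\Big\|^{1/2}\Big)\leq2Ne^{-u^2/2}\qquad\forall u>0.
$$
\end{Theorem}

Suppose that, for each $j$, we are given at most $2^{C(j+1)}$ such sums. Suppose also that the matrices in each sum are random, but depend only on variables $g_n$ that do not occur in that sum. By conditioning and the Borel--Cantelli lemma, almost surely all these sums satisfy
\begin{equation}\label{eq:BC}
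\Big\|\sum g_nY_n\Big\|\lesssim(1+j+\log N)^{1/2}\Big\|\sum Y_n^2\Big\|^{1/2}.
\end{equation}
Taking $N=1$, and using a net of $\T^d$ and Bernstein's inequality, we get
\begin{equation}\label{eq:sup}
\|\partial^\alpha G_j\|_\infty\lesssim(1+j)^{1/2}2^{j(|\alpha|-r)},
\end{equation}
both almost surely and in expectation.

\begin{Theorem}(Young \cite{Young})\label{thm:young}
Let $\gamma>\frac12$, and let $Y,W$ be $C^1$ operator valued functions on a compact interval containing $0$. Then $\|t\mapsto\int_0^tY'W\|_{C^\gamma}\lesssim\|Y\|_{C^\gamma}\|W\|_{C^\gamma}$.
\end{Theorem}

The next statement follows from the Gaussian and H\"older bounds for the heat kernel (see \cite{DOS} for the passage to spectral multipliers).

\begin{Theorem}(Nash, Aronson)\label{thm:heat}
Let $B$ be real, symmetric, bounded and uniformly elliptic. Let $\psi\in C_c^\infty(0,\infty)$ and $\lambda\geq1$. The kernel of $\psi(\sqrt{L_B}/\lambda)$ is $O(\lambda^d\langle\lambda|x-y|\rangle^{-M})$ for all $M$, and
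$$\|\psi(\sqrt{L_B}/\lambda)(\delta_y-\delta_{y'})\|_1\lesssim(\lambda|y-y'|)^c$$
for some $c>0$. The constants depend on $B$ only through its ellipticity bounds. The Littlewood--Paley inequalities for $L_B$ hold on $L^p$, $1<p<\infty$.
\end{Theorem}

Finally, let $a$ be compactly supported with $|\partial^\beta a|\lesssim1$, and let $\Psi$ be real with $|\partial^\beta\Psi|\lesssim1$ on $\supp a$ for $|\beta|\geq2$. Integration by parts with $\langle\nabla\Psi\rangle^{-2}(1-i\nabla\Psi\cdot\nabla)$ gives
\begin{equation}\label{eq:ibp}
\Big|\int e^{i\Psi}a\Big|\lesssim\int_{\supp a}\langle\nabla\Psi\rangle^{-M}\qquad\forall M.
\end{equation}

\section{The geodesic flow}\label{sec:flow}

We switch on the blocks of $G$ one after the other. For $j\geq0$ and $\theta\in[j-1,j]$, set
$$
G^\theta=\sum_{i<j}G_i+(\theta-j+1)G_j,\qquad H^\theta(x,\xi)=\mathfrak h(x,G^\theta(x),\xi),
$$
where $\mathfrak h(x,g,\xi)=(F(x,g)\xi\cdot\xi)^{1/2}$. Let $(X^\theta,\Xi^\theta)(t,y,\eta)$ be the Hamiltonian flow of $H^\theta$, lifted to $\R^d$. We assume that
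\begin{equation}\label{eq:K}
\sum_j2^j\|G_j\|_\infty\leq K,
\end{equation}
and allow constants to depend on $F$ and $K$. For $\theta\leq k$, $\mu=2^k$ and $|\xi|\sim1$, we then have
\begin{equation}\label{eq:Hder}
|\partial_x^\alpha\partial_\xi^{\alpha'}H^\theta|\lesssim\mu^{(|\alpha|-1)_+},\qquad
\partial_x^\alpha H^\theta=\mathfrak h_g\,\partial^\alpha G^\theta+O(\mu^{|\alpha|-2})\quad\text{if }|\alpha|\geq2.
\end{equation}
For $|\eta|=1$, we have $|\Xi|\sim|\dot X|\sim1$. The functions $\Xi$, $\dot X$ and $\mathfrak h_g(X,G^\theta(X),\Xi)$ are uniformly Lipschitz in $t$. The only large coefficient in the linearised flow is $H_{xx}$, and we only need to control its primitive.

\begin{Lemma}\label{lem:lin}
Along a trajectory of $H=H^\theta$, and for $|t|\leq T$, let
$$
\dot u=H_{\xi x}u+H_{\xi\xi}v+f_1,\qquad\dot v=-H_{xx}u-H_{x\xi}v+f_2.
$$
Assume that $|\int_0^tH_{xx}|\leq\epsilon/T$, and that $|u(0)|/T$, $|v(0)|$, $|f_1|$ and $|\int_0^tf_2|$ are at most $M$. If $\epsilon$ and $T$ are small enough, then $|u|/T+|\dot u|+|v|\lesssim M$.
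\end{Lemma}

\begin{proof}
The first equation gives $|u|/T+|\dot u|\lesssim M+\sup|v|$. Integration by parts gives $|\int_0^tH_{xx}u|\leq\epsilon(\sup|u|/T+\sup|\dot u|)$. By the second equation, $\sup|v|\lesssim M+(\epsilon+T)\sup|v|$.
\end{proof}

Fix $y_0$, a unit vector $\eta_0$, an integer $k\geq0$, and $T>0$. Define
\begin{gather*}
\mathcal I_j(t,z)=\int_0^tG_j\big(X^{j-1}(t',y_0,\eta_0)+z\big)\,dt',\\
\kappa_m=T\sum_{j=0}^k\max_{|\alpha|\leq m}2^{j(2-|\alpha|)}\sup_{|t|\leq T,\ |z|\leq2^{-j}}|\partial_z^\alpha\mathcal I_j(t,z)|.
\end{gather*}
The curve in the definition of $\mathcal I_j$ is independent of $G_j$. The next result is deterministic.

\begin{Prop}\label{prop:flow}
There exists $\epsilon_0=\epsilon_0(F,K)>0$ with the following property. Assume that $T\leq\epsilon_0$ and $\kappa_3\leq\epsilon_0$. Let $\mu=2^k$, $(H,X,\Xi)=(H^k,X^k,\Xi^k)$ and $\mathcal D=(T\partial_y,\partial_\eta)$. Then, for $|t|\leq T$, $|y-y_0|\leq\epsilon_0/\mu$, $\eta=\eta_0$ and $|\beta|\geq1$,
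\begin{equation}\label{eq:flow}
T^{-1}|\mathcal D^\beta X|+|\partial_t\mathcal D^\beta X|+|\mathcal D^\beta\Xi|\lesssim(1+T\mu)^{|\beta|-1}.
\end{equation}
The constant depends on $F,K,\beta$ and an upper bound for $\kappa_{|\beta|+2}$. Moreover, $|\int_0^tH_{xx}|\lesssim\kappa_3/T+T$ along these trajectories.
\end{Prop}

\begin{proof}
Call a trajectory $(X,\Xi)$ of $H^\theta$ \emph{close} if, on $[-T,T]$,
\begin{equation}\label{eq:close}
|X-X^{j-1}(\cdot,y_0,\eta_0)|+T|\Xi-\Xi^{j-1}(\cdot,y_0,\eta_0)|\leq2^{-j}\quad\text{for }0\leq j\leq\min(\theta+1,k).
\end{equation}
For such a trajectory, $Z=X-X^{j-1}(\cdot,y_0,\eta_0)$ satisfies $|\dot Z|\lesssim2^{-j}/T$, by Hamilton's equations and \eqref{eq:K}. The chain rule gives
$$
\int_0^t\partial^\alpha G_j(X)\,dt'=\partial_z^\alpha\mathcal I_j(t,Z(t))-\int_0^t\nabla_z\partial_z^\alpha\mathcal I_j(t',Z(t'))\cdot\dot Z(t')\,dt'.
$$
Summing over the same range of $j$, we obtain
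\begin{equation}\label{eq:xray}
\sum_j2^{j(2-|\alpha|)}\sup_{|t|\leq T}\Big|\int_0^t\partial^\alpha G_j(X)\Big|\lesssim\frac{\kappa_{|\alpha|+1}}T.
\end{equation}
Since $\mathfrak h_g$ is Lipschitz along the trajectory, \eqref{eq:Hder} and an integration by parts give $|\int_0^tH^\theta_{xx}|\lesssim\kappa_3/T+T$. Thus Lemma \ref{lem:lin} applies along close trajectories.

We now show, by continuity in $\theta\in[-1,k]$, that the trajectory of $H^\theta$ starting at $(y_0,\eta_0)$ is close. For $\theta\in(i-1,i)$, its $\theta$ derivative solves the system of Lemma \ref{lem:lin} with zero data and
$$
f_1=O(2^{-i}),\qquad f_2=-\mathfrak h_g\nabla G_i(X)+O(2^{-i}).
$$
As long as the trajectory is close, \eqref{eq:xray} allows us to take $M\lesssim\epsilon_02^{-i}/T$. Integrating from $j-1$ to $\theta$ bounds the left side of \eqref{eq:close} by $C\epsilon_02^{-j}\leq\frac142^{-j}$. This closes the argument. Next we fix $\theta=k$, and move the initial point along the segment from $y_0$ to $y$. The $y$ derivative solves the homogeneous system, with $M\sim1/T$. The left side of \eqref{eq:close} therefore increases by at most $C|y-y_0|\leq\frac142^{-k}$, and these trajectories are close too. This proves the last assertion, and \eqref{eq:flow} for $|\beta|=1$.

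For $|\beta|\geq2$ we use induction. Let $N=1+T\mu$. The pair $\mathcal D^\beta(X,\Xi)$ solves the system with zero data. The source $f_1$ is a sum of terms $(\partial_x^\alpha\partial_\xi^{\alpha'}H_\xi)w$, and $f_2$ is a sum of terms $(\partial_x^\alpha\partial_\xi^{\alpha'}H_x)w$. Here $l=|\alpha|+|\alpha'|\geq2$, and $w$ is a product of $|\alpha|$ derivatives of $X$ and $|\alpha'|$ derivatives of $\Xi$. By induction, $|w|\lesssim T^{|\alpha|}N^{|\beta|-l}$. By \eqref{eq:Hder}, all these terms are $O(N^{|\beta|-1})$, apart from the contributions $\mathfrak h_g(\nabla\partial^\alpha G^k)w$ to $f_2$ with $\alpha'=0$. For those, $w$ contains only derivatives of $X$, so $|\dot w|\lesssim T^{l-1}N^{|\beta|-l}$. By \eqref{eq:xray}, the primitive of $\nabla\partial^\alpha G^k(X)$ is $O(\kappa_{l+2}\mu^{l-1}/T)$. Integrating by parts, we find that the primitive of such a contribution is $O((T\mu)^{l-1}N^{|\beta|-l})$. Lemma \ref{lem:lin} thus applies with $M\lesssim N^{|\beta|-1}$.
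\end{proof}

From here until the end of Section \ref{sec:wave}, we assume that $r>\frac32$, and fix $\delta\in(0,\frac1{100})$ such that
$$r>r_0:=\tfrac32+10\delta.$$
By \eqref{eq:sup}, condition \eqref{eq:K} holds almost surely for some $K$. Implicit constants may now depend on the realisation of $G$.

\begin{Prop}\label{prop:as}
Almost surely there exists $T_0\in(0,\epsilon_0]$ such that $\kappa_3\leq\epsilon_0$, and $\kappa_m\lesssim_m T$ for all $m$, uniformly in $T\leq T_0$, $k$, $y_0$ and $\eta_0$.
\end{Prop}

\begin{proof}
Let $X$ be a curve in $\T^d$ with $|\dot X|\sim1$ and $|\ddot X|\lesssim1$, and let $|I|\leq1$. We majorise the indicator of $\{|n|\leq2^j\}$ by a smooth bump and use Poisson summation. This gives
\begin{equation}\label{eq:var}
\sum_{|n|\leq2^j}\Big|\int_Ie^{in\cdot X(t)}dt\Big|^2\lesssim\iint_{I\times I}\frac{2^{jd}\,dt\,dt'}{\langle2^j\operatorname{dist}(X(t),X(t'))\rangle^{2}}\lesssim2^{j(d-1)}|I|.
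\end{equation}
Apply \eqref{eq:BC} to $\mathcal I_j$, with $(t,z,y_0,\eta_0)$ in a fixed $2^{-4j}$-net. Since $\mathcal I_j$ is uniformly Lipschitz in $(t,z)$, we get almost surely
$$
\sup_{|t|\leq1,\ z\in\T^d}|\mathcal I_j(t,z)|\leq C_02^{-j(2+\delta)}
$$
for all $j$, and all $(y_0,\eta_0)$ in the $j$-th net.

We claim that this holds for every $(y_0,\eta_0)$ and $|t|\leq T_0$, with constant $C_0+C_1$, where $C_1=C_1(F,K)$. For $j=0$ it follows from \eqref{eq:K}. If it holds for $j\leq k$, then Bernstein's inequality in $z$ gives $\kappa_m\lesssim_m(C_0+C_1)T$. Choose $T_0$, independently of $k$, so that this implies $\kappa_3\leq\epsilon_0$. By Proposition \ref{prop:flow}, $X^k$ is then Lipschitz in $(y_0,\eta_0)$, with a constant depending only on $F$ and $K$. Hence so is $\mathcal I_{k+1}$, and the claim for $j=k+1$ follows from the bound on the net.
\end{proof}

Thus \eqref{eq:flow} holds at every point, for all $k$ and all $T\leq T_0$, and $|\int_0^tH_{xx}|\lesssim1$. The choice $T=|t|$ gives $\partial_\eta X=O(t)$ and $\partial_t\partial_\eta X=O(1)$, hence $\partial_\eta\Xi=I+O(t)$ by an integration by parts. Using also $T=T_0$, we conclude that
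\begin{equation}\label{eq:short}
\partial_yX=I+O(t),\qquad\partial_\eta X=tH_{\xi\xi}(y,\eta)+O(t^2).
\end{equation}

\section{The truncated wave group}\label{sec:trunc}

Let $\lambda$ be a large dyadic number, and choose $k$ such that $\mu=2^k\sim\lambda^{\frac12-\delta}$. Set
$$
A^\flat=F(x,G^k(x)),\qquad P=\sqrt{L_{A^\flat}},\qquad U(t)=e^{-itP}.
$$
A term is \emph{negligible} if it is $O(\lambda^{-M})$ for any prescribed $M$. The other terms in the same formula may depend on $M$.

Let $\psi\in C_c^\infty(0,\infty)$. There exists $\chi\in C_c^\infty(\R^d\setminus\{0\})$ such that
\begin{equation}\label{eq:loc}
(I-\chi(D/\lambda))\psi(P/\lambda)\ \text{ is negligible from $L^2$ to every Sobolev space.}
\end{equation}
Indeed, for $\tau/\lambda\in\supp\psi$, the operator $P^2-\tau^2$ is elliptic outside an annulus $|\xi|\sim\lambda$, and each derivative of its coefficients costs at most $\lambda^{1/2}$. The elliptic parametrix gives \eqref{eq:loc} on each eigenfunction, and there are $O(\lambda^d)$ relevant eigenfunctions.

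Let $\mathcal S_T$ be the class of functions on $\{|t|\leq T,\ |\xi|\sim1\}$ such that
$$|(T\partial_{t,x})^\alpha\partial_\xi^\beta a|\lesssim(1+T\mu)^{|\alpha|+|\beta|}.$$
Although $A^\flat$ is not bounded in $C^2$ as $\lambda\to\infty$, Lax's construction works on a fixed time interval.

\begin{Prop}\label{prop:lax}
There exists $t_0>0$, independent of $\lambda$, such that the following holds for $|t|\leq t_0$ and $\chi\in C_c^\infty(\R^d\setminus\{0\})$. Up to a negligible term, the kernel of $U(t)\chi(D/\lambda)$ is the periodisation of
\begin{equation}\label{eq:lax}
(2\pi)^{-d}\int e^{i(\phi(t,x,\xi)-y\cdot\xi)}a(t,x,\xi/\lambda)\chi(\xi/\lambda)\,d\xi.
\end{equation}
The phase is homogeneous of degree one in $\xi$, and $(X,\Xi)(t,\nabla_\xi\phi,\xi)=(x,\nabla_x\phi)$. Uniformly for $\lambda^{-1}\leq T\leq t_0$, the functions $a$, $T\partial_x^2\phi$, $\partial_x\partial_\xi\phi$ and $T^{-1}\partial_\xi^2\phi$ belong to $\mathcal S_T$. For $|\xi|\sim1$,
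\begin{equation}\label{eq:hess}
|\nabla_\xi\phi-x|\sim|t|,\qquad\partial_\xi^2\phi=-tH_{\xi\xi}(x,\xi)+O(t^2).
\end{equation}
\end{Prop}

\begin{proof}
By \eqref{eq:short}, $y\mapsto X(t,y,\xi)$ is a diffeomorphism for $|t|\leq t_0$. The method of characteristics therefore solves $\partial_t\phi+H(x,\nabla_x\phi)=0$, $\phi|_{t=0}=x\cdot\xi$, and \eqref{eq:short} gives \eqref{eq:hess}.

Consider maps whose first derivatives, in the variables $(t/T,x/T,\xi)$, belong to $\mathcal S_T$. Composition with such a map preserves $\mathcal S_T$, and its inverse is of the same kind if the Jacobian is bounded below. The map $(t/T,y/T,\eta)\mapsto(t/T,X/T,\Xi)$ is of this kind. This follows from \eqref{eq:flow}, and from Hamilton's equations for the time derivatives, since $H_\xi$ and $TH_x$ are in $\mathcal S_T$. We obtain the stated bounds for $\phi$, and $T\Box\phi\in\mathcal S_T$, where $\Box=\partial_t^2+P^2$.

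We now integrate the transport equations
$$
2\partial_t\phi\,\big(\partial_t+H_\xi(x,\nabla_x\phi)\cdot\nabla_x\big)a_l+(\Box\phi)a_l=i\Box a_{l-1}
$$
along the characteristics, with $a_{-1}=0$, and with initial value $1$ for $l=0$ and $0$ for $l\geq1$. This gives $a_l\in((1+T\mu)^2/T)^l\mathcal S_T$. We have $(1+T\mu)^2\lesssim\lambda T$, so $a=\sum_{l\leq l_0}\lambda^{-l}a_l$ belongs to $\mathcal S_T$. For $T=t_0$, each step gains a factor $\mu^2/\lambda\sim\lambda^{-2\delta}$.

Let $v(t)$ be the result of applying the periodisation of \eqref{eq:lax} to $f$. Then $v(0)=\chi(D/\lambda)f$, and $\Box v$ is negligible in any given Sobolev norm if $l_0$ is large. Hence $w=(\partial_t+iP)v$ equals $e^{itP}w(0)$ up to a negligible term. For $\zeta\in C_c^\infty(-t_0,t_0)$ of integral one, $w(0)$ is thus $\int\zeta(t)e^{-itP}w(t)\,dt$ up to a negligible term. This integral is negligible, because $P\geq0$, while $\partial_t\phi\leq-c\lambda$ in \eqref{eq:lax}. So $w$ is negligible, and so is $v(t)-U(t)v(0)$.
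\end{proof}

\begin{Cor}\label{cor:disp}
Let $\psi\in C_c^\infty(0,\infty)$.

(i) For admissible $(q,p)$, we have $\|U(t)\psi(P/\lambda)f\|_{L^q([-1,1];L^p)}\lesssim\lambda^\sigma\|f\|_2$.

(ii) For $\lambda^{\delta-1}\lesssim|t|\leq t_0$, the kernel of $\nabla U(t)\psi(P/\lambda)\nabla^*$ is negligible when $\operatorname{dist}(x,y)\leq c|t|$.
\end{Cor}

\begin{proof}
Let $\lambda^{-1}\leq|t|\leq t_0$, and take $T=|t|$. After the substitution $\xi=(\lambda/|t|)^{1/2}\zeta$, the integral \eqref{eq:lax} satisfies the hypotheses of \eqref{eq:ibp}. If $|x-y|\leq c|t|$ or $|x-y|\geq C|t|$, the gradient of the phase is at least of size $(\lambda/|t|)^{1/2}(|t|+|x-y|)$. The same applies to the $x$ derivatives of \eqref{eq:lax}. Together with \eqref{eq:loc} and Theorem \ref{thm:heat}, this proves (ii).

Next restrict $\xi$ to a small cone, say around the first axis, and fix $\zeta_1$. By \eqref{eq:hess}, the Hessian in the remaining $d-1$ variables is uniformly definite if $t_0$ is small. By \eqref{eq:ibp}, the integral in these variables is $O(1)$. Hence
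$$\|U(t)\psi(P/\lambda)\|_{L^1\to L^\infty}\lesssim\lambda^d\langle\lambda t\rangle^{-\frac{d-1}2},\qquad|t|\leq t_0.$$
The theorem of Keel and Tao \cite{KT} gives (i) on intervals of length $t_0$, and we add up finitely many of these.
\end{proof}

\section{Wave packets}\label{sec:packets}

On $\R^d\times S^{d-1}$, and on its quotient $\T^d\times S^{d-1}$, we use the quasi-distance
$$
\rho((x,\omega'),(y,\omega))=|x-y|+|\omega-\omega'|+|\omega\cdot(x-y)|^{1/2}.
$$
It is equivalent to the Carnot--Carath\'eodory distance of the contact structure, see \cite[Section 2]{HPR}. The flow of $H=H^k$ induces contact diffeomorphisms $\Phi_t$. For $t$ in a bounded interval, their first derivatives are bounded uniformly in $\lambda$, by \eqref{eq:flow} and the group law. They are therefore uniformly bi-Lipschitz for $\rho$.

Let $\mathcal N_t(y,\alpha)\subset\T^d$ be the projection of the $\alpha$-neighbourhood, for $\rho$, of $\Phi_t(\{y\}\times S^{d-1})$. For $\alpha\lesssim1$, this neighbourhood is covered by $O(\alpha^{1-d})$ balls of radius $O(\alpha)$. Each of them has a projection of measure $O(\alpha^{d+1})$. Hence
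\begin{equation}\label{eq:shell}
|\mathcal N_t(y,\alpha)|\lesssim\alpha^2.
\end{equation}

\begin{Def}
Let $\Delta_\omega$ be the dilation by $\lambda$ in the direction $\omega$, and by $\lambda^{1/2}$ on $\omega^\perp$. A packet at $(y,\omega)$ is the periodisation of a function $\lambda^{\frac{d+1}2}f(\Delta_\omega(x-y))$ with Fourier support in $\{|\xi|\sim\lambda,\ \xi\cdot\omega\geq0\}$, where $f$ belongs to a bounded subset of the Schwartz space. It is narrow if, in addition, $|\xi/|\xi|-\omega|\lesssim\lambda^{-1/2}$ on that support.
\end{Def}

Packets are bounded in $L^1$. An angular partition of unity gives
\begin{equation}\label{eq:second}
\chi(D/\lambda)\delta_y=\sum_\omega\chi_\omega(D)\delta_y,
\end{equation}
where there are $O(\lambda^{\frac{d-1}2})$ terms, and $\chi_\omega(D)\delta_y$ is a narrow packet at $(y,\omega)$.

\begin{Lemma}\label{lem:packets}
The following statements hold up to negligible terms.

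(i) For $t$ in a bounded interval, $U(t)$ maps packets at $(y,\omega)$ to packets at $\Phi_t(y,\omega)$. For $\psi\in C_c^\infty(0,\infty)$, $\psi(P/\lambda)$ maps packets at $(y,\omega)$ to packets at $(y,\omega)$.

(ii) Let $|\partial^\beta B|\lesssim\nu^{|\beta|}$ for all $\beta$, with $\nu\lesssim\lambda^{1-\delta}$, and let $0<\epsilon<\delta$. Then $L_B$ maps a packet at $(y,\omega)$ to a superposition, of polynomially bounded total mass, of packets at points within distance $O(\lambda^\epsilon(\lambda^{-1/2}+\nu/\lambda))$ of $(y,\omega)$.
\end{Lemma}

\begin{proof}
(i) By the group law, we may assume $|t|\leq t_0$. Moving the base point of a packet by a distance $R\lambda^{-1/2}$, with $R\leq\lambda^{1/4}$, changes each Schwartz seminorm by at most a power of $1+R$. A packet at $(y,\omega)$ is a sum of narrow packets at points $(y,\omega')$, with coefficients that decay rapidly in $\lambda^{1/2}|\omega-\omega'|$. It thus suffices to treat narrow packets. By \eqref{eq:lax}, we have to consider
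$$
v(x)=\lambda^{\frac{d+1}2}\int e^{i(\phi(t,x,\xi)-y\cdot\xi)}a(t,x,\xi/\lambda)\widehat f(\zeta)\,d\zeta,\qquad\xi=\Delta_\omega\zeta,
$$
where $\zeta$ ranges over a bounded set.

Let $z=\nabla_\xi\phi(t,x,\omega)$, and write $\xi=\xi_1\omega+\xi'$ with $\xi'\perp\omega$. By homogeneity, $\phi-z\cdot\xi=\xi_1E(\xi'/\xi_1)$, where $E$ vanishes to second order at $0$, and $|\partial^\beta E|\lesssim\mu^{|\beta|-2}$ for $|\beta|\geq2$. Since $\mu\leq\lambda^{1/2}$, all $\zeta$ derivatives of $\phi-z\cdot\xi$ and of $a$ are bounded. As in \cite{sss}, we get $|v(x)|\lesssim\lambda^{\frac{d+1}2}\langle\Delta_\omega(z-y)\rangle^{-M}$.

Write $\Phi_t(y,\omega)=(y_t,\omega_t)$ and $\Phi_t(z,\omega)=(x,\omega_x)$. The Lipschitz property gives
$$
\lambda^{1/2}\rho((x,\omega_x),(y_t,\omega_t))\lesssim\langle\Delta_\omega(z-y)\rangle.
$$
So $v$ decays rapidly in both $|\Delta_{\omega_t}(x-y_t)|$ and $\lambda^{1/2}|\omega_x-\omega_t|$. A derivative $\Delta_{\omega_t}^{-1}\nabla_x$ is harmless when it falls on $a$. On the exponential it produces the factor $\Delta_{\omega_t}^{-1}\nabla_x\phi(t,x,\xi)$. This factor, and its derivatives in $\zeta$ and $\Delta_{\omega_t}x$, are $O(1+\lambda^{1/2}|\omega_x-\omega_t|)$, by homogeneity and Proposition \ref{prop:lax} with $T=t_0$. Hence the rescaled derivatives of $v$ have the same decay. Finally, non-stationary phase in $x$ shows that $\widehat v$ is negligible outside $\{|\xi|\sim\lambda,\ \xi\cdot\omega_t\geq c\lambda\}$.

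For the second statement, write $\psi(P/\lambda)=\int\lambda\check\psi(\lambda t)U(t)\,dt$ with $\check\psi$ a Schwartz function, and note that $\Phi_t$ moves points by $O(|t|^{1/2})$ for $|t|\leq1$.

(ii) Let $v$ be the image. It is negligible outside $\{|x-y|^2+|\omega\cdot(x-y)|\leq\lambda^{2\epsilon-1}\}$. Its Fourier transform is negligible unless $|\xi|\sim\lambda$ and $|\xi/|\xi|-\omega|\lesssim\lambda^\epsilon(\lambda^{-1/2}+\nu/\lambda)$. It remains to write $\chi(D/\lambda)v=\sum_{\omega'}\int v(x)\chi_{\omega'}(D)\delta_x\,dx$, using \eqref{eq:second}.
\end{proof}

\section{High frequency perturbations}\label{sec:high}

Choose $k'$ such that $2^{k'}\sim\lambda^{1-\delta}$. For $k<j\leq k'$, set $B_j=\partial_gF(x,G^k)G_j$, and let $B=\sum_jB_j$. By \eqref{eq:sup} and Taylor's formula,
\begin{equation}\label{eq:taylor}
\|A-A^\flat\|_\infty^2+\|A-A^\flat-B\|_\infty\lesssim\mu^{-2r_0}+2^{-k'r_0}\lesssim\lambda^{-\frac32-\delta}.
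\end{equation}

We first define the perturbation of $P$ caused by $B_j$. Fix a real $\vartheta\in C_c^\infty(\frac18,8)$, equal to $1$ on $[\frac14,4]$, and let $\Pi=\vartheta(P/\lambda)$. Define $w$ and $Q_j$ by
\begin{gather*}
\iint w(t,t')e^{-i(t\tau+t'\tau')}dt\,dt'=\frac{\vartheta(\tau/\lambda)\vartheta(\tau'/\lambda)}{\tau+\tau'},\\
Q_j=\iint w(t,t')\,U(t)\Pi L_{B_j}\Pi U(t')\,dt\,dt'.
\end{gather*}
Then $|w|\lesssim\lambda\langle\lambda t\rangle^{-M}\langle\lambda t'\rangle^{-M}$, the operator $Q_j$ is self-adjoint, and $\|Q_j\|\lesssim\lambda2^{-jr_0}$. For $j$ near $k$, this bound is a positive power of $\lambda$. The time integrals of $Q_j$ are much smaller. Set
\begin{equation}\label{eq:eps}
\epsilon_j=\lambda2^{-j(2+9\delta)},\qquad\text{so that}\qquad\sum_{j>k}\epsilon_j\lesssim\lambda^{-2\delta}.
\end{equation}

\begin{Prop}\label{prop:nck}
Almost surely, for all $\lambda$, all $k<j\leq k'$ and all intervals with $|I|\leq1$,
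$$
\Big\|\int_IU(-t)Q_jU(t)\,dt\Big\|\lesssim\epsilon_j|I|^{\frac12+\delta}.
$$
\end{Prop}

\begin{proof}
Let $\nu=2^j$ and $Y(I)=\int_IU(-t)\Pi L_{B_j}\Pi U(t)\,dt$. We have $\|w\|_1\lesssim\lambda^{-1}$ and $\|Y(I)\|\lesssim\lambda^2\nu^{-r_0}|I|$. Taking a geometric mean with weights $2\delta$ and $1-2\delta$, we see that it suffices to prove
\begin{equation}\label{eq:half}
\|Y(I)\|\lesssim\lambda^2\nu^{-r_0-\frac12}|I|^{\frac12}.
\end{equation}
The norm depends only on $|I|$, and \eqref{eq:half} is clear for $|I|\leq\nu^{-1}$. By subdividing, we may assume that $I=[0,2^{-l}]$, with $\nu^{-1}\leq2^{-l}\leq t_0$.

Write $Y(I)=\sum c_ng_nY_n$, with $n$ in the $j$-th block. The $Y_n$ are self-adjoint, act on a space of dimension $O(\lambda^d)$, and depend only on $G^k$. So \eqref{eq:BC} applies, and we have to estimate $\sum\|Y_nf\|_2^2$ for $\|f\|_2=1$. We have
$$
Y_nf=\int_IU(-t)\Pi\nabla^*(e_nv(t))\,dt,\qquad v(t)=\partial_gF(x,G^k)\nabla\Pi U(t)f,
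$$
with $\|v(t)\|_2\lesssim\lambda$. Let $\zeta\in C_c^\infty(\R^d)$ be non-negative and equal to $1$ on the unit ball. Then
$$
\sum_n\|Y_nf\|_2^2\lesssim\sum_{n\in\Z^d}\zeta(n/\nu)\Big\|\int_IU(-t)\Pi\nabla^*(e^{in\cdot x}v(t))dt\Big\|_2^2=\iint_{I\times I}\langle S(t-t')v(t'),v(t)\rangle\,dt\,dt',
$$
where
$$S(t)=\sum_n\zeta(n/\nu)\,e^{-in\cdot x}\,\nabla U(t)\Pi^2\nabla^*\,e^{in\cdot x}.$$
Clearly $\|S(t)\|\lesssim\nu^d\lambda^2$. The kernel of $S(t)$ is that of $\nabla U(t)\Pi^2\nabla^*$, multiplied by $\sum_n\zeta(n/\nu)e^{in\cdot(y-x)}$. For any $\epsilon>0$, this factor is negligible when $\operatorname{dist}(x,y)\geq c\lambda^\epsilon/\nu$. By Corollary \ref{cor:disp}(ii), $S(t)$ is therefore negligible for $\lambda^\epsilon/\nu\leq|t|\leq t_0$. It follows that
$$
\Big\|\sum c_n^2Y_n^2\Big\|\lesssim\lambda^{4+\epsilon}\nu^{-2r-1}|I|.
$$
Since $r>r_0$ and $\nu\geq\lambda^{1/3}$, \eqref{eq:BC} gives \eqref{eq:half}.
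\end{proof}

Let $Q=\sum_jQ_j$. We have the Born series
\begin{equation}\label{eq:born}
e^{-it(P+Q)}=U(t)W(t),\qquad W=I+\sum_{l\geq1}\ \sum_{\mathbf j=(j_1,\ldots,j_l)}W_{\mathbf j},
\end{equation}
where $W_\emptyset=I$ and $W_{(\mathbf j,j)}(t)=-i\int_0^tU(-t')Q_jU(t')W_{\mathbf j}(t')\,dt'$. On a bounded time interval, Proposition \ref{prop:nck} and Theorem \ref{thm:young} give
\begin{equation}\label{eq:W}
\|W_{\mathbf j}\|_{C^{1/2+\delta}(B(L^2))}\leq C^l\epsilon_{j_1}\cdots\epsilon_{j_l}.
\end{equation}
By \eqref{eq:eps}, for large $\lambda$ the terms of length at least $l$ contribute $O(\lambda^{-2\delta l})$.

\begin{Prop}\label{prop:approx}
Let $\psi\in C_c^\infty(\frac12,2)$. For $t$ in a bounded interval,
$$
\big\|e^{-it\sqrt L}\psi(\sqrt L/\lambda)-U(t)W(t)\ps i(P/\lambda)\big\|_{B(L^2)}\lesssim\lambda^{-\frac12-\delta}.
$$
\end{Prop}

\begin{proof}
Let $A'$ range over matrix functions with fixed ellipticity bounds. The resolvent $\mathcal R=(I+\lambda^{-2}L_{A'})^{-1}$ satisfies $\|\nabla\mathcal R\|\lesssim\lambda$ and $\|\nabla\mathcal R\nabla^*\|\lesssim\lambda^2$. By the resolvent identity, its first two derivatives with respect to $A'\in L^\infty$ are bounded, uniformly in $\lambda$. The same holds for $\varphi(\sqrt{L_{A'}}/\lambda)$ when $\varphi\in C_c^\infty(0,\infty)$, because this operator is an integral of $e^{i\theta\mathcal R}$ against a Schwartz function of $\theta$.

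Choose $\varphi$ real, with $\varphi(\tau)=\tau$ on $[\frac18,8]$, and set $\mathcal H(A')=\lambda\varphi(\sqrt{L_{A'}}/\lambda)$. By \eqref{eq:taylor},
\begin{equation}\label{eq:lin}
\mathcal H(A)=\mathcal H(A^\flat)+\mathcal H'(A^\flat)B+O(\lambda^{-\frac12-\delta}),\qquad\psi(\sqrt L/\lambda)=\psi(P/\lambda)+O(\lambda^{-\frac34}).
\end{equation}
Let $Pf=\tau f$, with $\|f\|_2=1$ and $\lambda/3\leq\tau\leq3\lambda$. First order perturbation theory gives
$$
(\mathcal H'(A^\flat)B)f=\frac{\lambda\varphi(P/\lambda)-\tau}{P^2-\tau^2}L_Bf,\qquad Qf=\frac{\vartheta(P/\lambda)^2}{P+\tau}L_Bf.
$$
The $l$-fold commutator of $P^2$ with $L_{B_j}$ is a differential operator of order at most $l+2$. In each of its terms, at least $l$ of the $2l+2$ derivatives thus fall on coefficients, at a cost $O(\lambda^{1-\delta})$ each. With \eqref{eq:loc}, this gives
$$\|(P^2-\tau^2)^lL_{B_j}f\|_2\lesssim\lambda^{2l+2-l\delta}.$$
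So, for any fixed $c>0$, the part of $L_{B_j}f$ with spectrum outside $[\tau-c\lambda,\tau+c\lambda]$ is negligible.

This has two consequences. First, $P+Q$ and $\mathcal H(A^\flat)+\mathcal H'(A^\flat)B$ agree, up to a negligible term, on the spectral subspace of $P$ for $[\lambda/3,3\lambda]$. Second, for any $f\in L^2$, the function $v(t)=U(t)W(t)\psi(P/\lambda)f$ lies in this subspace up to a negligible term. To see this, truncate \eqref{eq:born} at a fixed length $l$, and take $c=1/(10l)$. By \eqref{eq:lin}, we conclude that
$$\|(\partial_t+i\mathcal H(A))v(t)\|_2\lesssim\lambda^{-\frac12-\delta}\|f\|_2.$$
Since $\mathcal H(A)=\sqrt L$ on the range of $\psi(\sqrt L/\lambda)$, Duhamel's formula and the second part of \eqref{eq:lin} finish the proof.
\end{proof}

\section{The wave group}\label{sec:wave}

The wave group of $L$ differs from the truncated one by an operator that is better, on $L^1$, than the Peral--Miyachi exponent requires.

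\begin{Lemma}\label{lem:L1}
Let $\psi\in C_c^\infty(\frac12,2)$, and let $\widetilde\psi\in C_c^\infty(0,\infty)$ equal $1$ on $[\frac12,2]$. For $t$ in a bounded interval,
$$
\big\|e^{-it\sqrt L}\psi(\sqrt L/\lambda)-U(t)\psi(P/\lambda)\widetilde\psi(\sqrt L/\lambda)\big\|_{B(L^1)}\lesssim\lambda^{\frac{d-1}2-\delta}.
$$
\end{Lemma}

\begin{proof}
We compose the approximation of Proposition \ref{prop:approx} on the right with $\widetilde\psi(\sqrt L/\lambda)$. This operator is bounded on $L^1$, and has norm $O(\lambda^{d/2})$ from $L^1$ to $L^2$. Since $\T^d$ has finite measure, the error in that proposition is acceptable. So are the terms of \eqref{eq:born} of length greater than $1/\delta$.

Consider $\mathbf j$ of length $1\leq l\leq1/\delta$, with largest entry $j$. Set
$$\alpha=\lambda^{-1/2}+2^j/\lambda,\qquad v=U(t)W_{\mathbf j}(t)\psi(P/\lambda)\delta_y.$$
By \eqref{eq:W}, $\|v\|_2\lesssim\epsilon_j\lambda^{d/2}$. On the other hand, $v$ is an integral of functions
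$$
U(t-t_l)Q_{j_l}U(t_l-t_{l-1})\cdots Q_{j_1}U(t_1)\psi(P/\lambda)\delta_y.
$$
We follow packets through this product, ignoring negligible terms. By \eqref{eq:loc}, \eqref{eq:second} and Lemma \ref{lem:packets}, $\psi(P/\lambda)\delta_y$ is a sum of packets at points of $\{y\}\times S^{d-1}$. Each factor $U$ transports packets by the flow. Each factor $Q_{j_i}$ moves them by $O(\lambda^\epsilon\alpha)$, because the times in its definition can be restricted to $O(\lambda^{2\epsilon-1})$. The flow is Lipschitz and $l$ is bounded, so $v$ is negligible outside $\mathcal N_t(y,C\lambda^\epsilon\alpha)$. By \eqref{eq:shell} and the Cauchy--Schwarz inequality,
$$
\|v\|_1\lesssim\lambda^{\frac d2+\epsilon}\alpha\epsilon_j\lesssim\lambda^{\frac{d-1}2-2\delta+\epsilon}.
$$
The last step uses \eqref{eq:eps} if $2^j\leq\lambda^{1/2}$, and $\alpha\epsilon_j\lesssim2^{-j(1+9\delta)}$ otherwise. There are $O((\log\lambda)^{1/\delta})$ such terms.
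\end{proof}

We can now prove our main result.

\begin{Theorem}\label{thm:main}
Let $d\geq2$, let $G$ be a random field of regularity $r>\frac32$, and let $L=-\dv(F(x,G(x))\nabla)$. Almost surely, the following statements hold.

(i) For all $p\in(1,\infty)$, the operator $(I+L)^{-\frac{s_p}2}\exp(it\sqrt L)$ is bounded on $L^p(\T^d)$, locally uniformly in $t\in\R$.

(ii) The Strichartz estimate \eqref{eq:Str} holds for every admissible pair $(q,p)$.
\end{Theorem}

\begin{proof}
We use a dyadic partition of the spectrum. A bounded part of the spectrum gives a finite rank operator with bounded kernel, so only large $\lambda$ matter.

(i) We show that $(I+L)^{-\frac{d-1}4+i\theta}e^{-it\sqrt L}$ maps the Hardy space $H^1(\T^d)$ to $L^1$, with polynomial growth in $\theta\in\R$. Its dyadic pieces are $\lambda^{-\frac{d-1}2}e^{-it\sqrt L}\psi_\lambda(\sqrt L/\lambda)$, where the seminorms of $\psi_\lambda\in C_c^\infty(\frac12,2)$ are uniformly bounded by polynomials in $\theta$. All our estimates involve only finitely many of these seminorms.

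The errors of Lemma \ref{lem:L1} are summable. Let $a$ be an atom, that is, a function of mean zero supported in a ball $B(y_0,\varrho)$, with $\|a\|_2\leq\varrho^{-d/2}$. It remains to bound $\sum_\lambda\|T_\lambda a_\lambda\|_1$, where
$$
T_\lambda=\lambda^{-\frac{d-1}2}U(t)\psi_\lambda(P/\lambda),\qquad a_\lambda=\widetilde\psi(\sqrt L/\lambda)a.
$$
Up to a negligible term, $T_\lambda\delta_y$ is an average of packets at points $\Phi_t(y,\omega)$. In particular, $T_\lambda$ is uniformly bounded on $L^1$. If $\lambda\varrho\leq1$, Theorem \ref{thm:heat} gives $\|a_\lambda\|_1\lesssim(\lambda\varrho)^c$, which is summable.

If $\lambda\varrho>1$, let $\mathcal N=\mathcal N_t(y_0,C\varrho^{1/2})$. By \eqref{eq:shell},
$$
\|T_\lambda a_\lambda\|_{L^1(\mathcal N)}\lesssim\varrho^{\frac12}\lambda^{-\frac{d-1}2}\|a\|_2\leq(\lambda\varrho)^{-\frac{d-1}2}.
$$
For $|y-y_0|\leq2\varrho$, we have $\rho(\Phi_t(y,\omega),\Phi_t(y_0,\omega))\lesssim\varrho^{1/2}$. For large $C$, this implies $\|T_\lambda\delta_y\|_{L^1(\mathcal N^c)}\lesssim(\lambda\varrho)^{-1}$. By Theorem \ref{thm:heat}, the $L^1$ norm of $a_\lambda$ outside $B(y_0,2\varrho)$ is also $O((\lambda\varrho)^{-1})$. These bounds are summable over $\lambda>1/\varrho$.

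Stein interpolation with the $L^2$ bound now gives (i) for $p\leq2$, and duality gives it for $p\geq2$.

(ii) By the Littlewood--Paley inequality, and since $p,q\geq2$, it suffices to bound $e^{-it\sqrt L}\psi(\sqrt L/\lambda)f$ by $\lambda^\sigma\|f\|_2$. We compose the approximation of Proposition \ref{prop:approx} on the left with $\widetilde\psi(\sqrt L/\lambda)$. This operator is bounded on $L^p$, and has norm $O(\lambda^{\sigma+1/q})$ from $L^2$ to $L^p$. As $q\geq2$, the error is acceptable.

Let $v(t)=\zeta(t)W(t)\psi(P/\lambda)f$, where $\zeta\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. By \eqref{eq:W}, $v$ is bounded in $C^{\frac12+\delta}(\R;L^2)$, and hence in $W^{\frac{1+\delta}2,2}(\R;L^2)$. Its Fourier transform in time thus satisfies $\int\|\widehat v(\tau)\|_2\,d\tau\lesssim\|f\|_2$. Moreover, each $\widehat v(\tau)$ has $P$-spectrum in $[\lambda/8,8\lambda]$. We conclude by applying Corollary \ref{cor:disp}(i) under the integral in
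$$U(t)v(t)=\frac1{2\pi}\int e^{it\tau}U(t)\widehat v(\tau)\,d\tau.\qedhere$$
\end{proof}

\section{Rougher coefficients}\label{sec:sharp}

\begin{Theorem}\label{thm:sharp}
Let $d\geq2$ and $1<r<\frac32$. Let $G=\sum\langle n\rangle^{-r-d/2}g_ne_n$ with independent standard Gaussians $g_n$, and let $L=-\dv(e^{2G}\nabla)$. Almost surely, \eqref{eq:Str} fails for every sharp admissible pair $(q,p)\neq(\infty,2)$.
\end{Theorem}

We add to $G$ a thin waveguide $h$ along a geodesic of its low frequency part. We show that $G+h$ violates \eqref{eq:Str} with high probability. When $r<\frac32$, the waveguide can be made arbitrarily small while its Cameron--Martin norm stays bounded. This allows us to pass from $G+h$ to $G$.

In this section, we write $\mathcal L_g=-\dv(e^{2g}\nabla)$. Fix a sharp pair $(q,p)$ with $q<\infty$, and a constant $C_*$. Let $\mathcal E$ be the closed set of those $g\in C^1(\T^d)$ for which $\mathcal L_g$ satisfies \eqref{eq:Str} with constant $C_*$.

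We choose, in this order, $K$ large, $R$ large and $\varepsilon$ small, and then let $\mu=2^k\to\infty$. Implicit constants may depend on $K$, but not on $R$, $\varepsilon$ or $\mu$. Terms $o(1)$ tend to zero as $\mu\to\infty$. Set
$$
T_1=\varepsilon\mu^{\frac{2r-3}3},\qquad T=\varepsilon^2T_1,\qquad\ell=\varepsilon/\mu,\qquad\lambda=T/\ell^2=T_1\mu^2.
$$
Then $T_1\to0$, $\ell/T^2\to0$, $\lambda T\to\infty$, and
\begin{equation}\label{eq:scales}
T_1^3\mu^{3-2r}=\varepsilon^3,\qquad\lambda^2T\mu^{-2r-1}=\varepsilon^5.
\end{equation}

We realise $G$ as a sum $G^\flat+G^\sharp$ of independent Gaussian series, where the $n$-th coefficient of $G^\sharp$ has variance
$$v_n=\min(\langle n\rangle^{-2r-d},\langle\mu\rangle^{-2r-d}).$$
Then $G^\flat$ is a field of regularity $r$, uniformly in $\mu$, with frequencies $|n|\leq\mu$. Since $r>1$, the proof of \eqref{eq:sup} gives
\begin{equation}\label{eq:sharpsmall}
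\|G^\sharp\|_{C^1}+\mu\|G^\sharp\|_\infty\leq1\quad\text{with probability }1-o(1).
\end{equation}

We apply Section \ref{sec:flow} to $G^\flat$, on the time interval $[-T_1,T_1]$, with $y_0=0$ and $\eta_0=(1,0,\ldots,0)$. Condition on the blocks below $j$, and assume that they satisfy \eqref{eq:K}. By \eqref{eq:var}, the increments of the Gaussian process $\partial_z^\alpha\mathcal I_j$ have standard deviation at most a constant times
$$
2^{j(|\alpha|-r-\frac12)}\big(|t-t'|^{1/2}+T_1^{1/2}2^j|z-z'|\big).
$$
By Dudley's inequality, its expected supremum over $|t|\leq T_1$, $|z|\leq2^{-j}$ is $O(2^{j(|\alpha|-r-1/2)}T_1^{1/2})$. Summing over $j\leq k$ and using \eqref{eq:scales}, we see that $\kappa_{d+10}$ has expectation $O(\varepsilon^{3/2})$ on the event \eqref{eq:K}. Let $\mathcal G$ be the event that $G^\flat$ satisfies \eqref{eq:K} and $\kappa_{d+10}\leq\epsilon_0$. Then
\begin{equation}\label{eq:good}
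\Prob(\mathcal G^c)\leq C/K+C_K\varepsilon^{3/2},
\end{equation}
with $C$ independent of $K$.

On $\mathcal G$, we use the coordinates
$$x=X(s,(0,y),\eta_0),\qquad|s|\leq2T,\quad y\in\R^{d-1},\quad|y|\leq2\ell.$$
Let $c_0=e^{G^\flat(0)}$. By \eqref{eq:flow}, the Jacobian matrix of this map is $\operatorname{diag}(c_0,I)+O(\varepsilon^2)$. By \eqref{eq:flow} and Hamilton's equations, its derivatives of order $1\leq l\leq d+8$ are $O(\mu^{l-1})$. Let $J$ be its Jacobian determinant. By the Gauss lemma, the metric $e^{-2G^\flat}dx^2$ takes the form $ds^2+\gamma_{ij}dy^idy^j$. Therefore
\begin{equation}\label{eq:normal}
J^{1/2}\mathcal L_{G^\flat}J^{-1/2}=-\partial_s^2-\sum\partial_{y_i}\gamma^{ij}\partial_{y_j}+O(\mu^2),
\end{equation}
where the last term is a function, $\gamma^{ij}=c_0^2\delta^{ij}+O(\varepsilon^2)$, and $\nabla\gamma^{ij}=O(\mu)$.

Let $\zeta\in C_c^\infty(\R^d)$ be supported in the unit ball, and equal to $1$ on the ball of radius $\frac12$. For $\tau\in[\lambda,2\lambda]$, define
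$$
h=\frac{c_0^2R^2|y|^2}{2T^2}\,\zeta\Big(\frac s{2T},\frac y{2\ell}\Big),\qquad
b_\tau=J^{-1/2}\zeta\Big(\frac sT,\frac y\ell\Big)\exp\Big(i(\tau-\tau_0)s-\frac{\tau R|y|^2}{2T}\Big),
$$
where $\tau_0=c_0^2(d-1)R/(2T)$. Off $\mathcal G$, set $h=0$. Note that $h$ depends only on $G^\flat$, and that $\|h\|_{C^1}=o(1)$. The beam $b_\tau$ has width $\ell/\sqrt R$, and
$$\|b_\tau\|_2\sim N:=\big(T(\ell/\sqrt R)^{d-1}\big)^{1/2}.$$

\begin{Lemma}\label{lem:beam}
On $\mathcal G$, we have $\|(\mathcal L_{G^\flat+h}-\tau^2)b_\tau\|_2\lesssim\lambda N/T$.
\end{Lemma}

\begin{proof}
We have $\mathcal L_{G^\flat+h}=e^{2h}\mathcal L_{G^\flat}+O(|\nabla h|)\nabla$, and we use \eqref{eq:normal}. The main terms are $b_\tau$ multiplied by
$$
-2\tau\tau_0+c_0^2\Big(\frac{(d-1)\tau R}T-\frac{\tau^2R^2|y|^2}{T^2}\Big)+2h\tau^2,
$$
and this vanishes on $\supp b_\tau$. We measure the other terms in $L^2$, in units of $\lambda N/T=N/\ell^2$. The $s$ derivatives of the cut-off contribute $O(1)$. So do its $y$ derivatives, because the Gaussian is $O(e^{-cR})$ where $|y|\sim\ell$, while $\nabla_y\zeta=O(|y|/\ell)$ if we take $\zeta$ radial. The errors in \eqref{eq:normal} contribute $O(\varepsilon^2R+\varepsilon\sqrt R+\varepsilon^2)$. All remaining terms come with a factor $\nabla h$, $\tau_0^2$, $h\tau\tau_0$, $h\ell^{-2}$ or $h^2\tau^2$, and contribute $o(1)$.
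\end{proof}

The beam survives the addition of the high frequencies.

\begin{Lemma}\label{lem:survive}
Fix $G^\flat$ in $\mathcal G$. There exist functions $u_\tau$, depending measurably on $\tau$ and $G^\sharp$, such that $\E\|u_\tau-b_\tau\|_2^2\lesssim\varepsilon^5N^2$ and, whenever \eqref{eq:sharpsmall} holds,
$$\|(\mathcal L_{G+h}-\tau^2)u_\tau\|_2\lesssim\lambda N/T.$$
\end{Lemma}

\begin{proof}
We use $x_1$ as an evolution variable. Write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$. We have $\|(D-\tau\eta_0/c_0)b_\tau\|_2=o(\lambda N)$. Let $\chi=\chi(D/\lambda)$ be a cut-off to a small neighbourhood of the segment $\{\tau\eta_0/c_0:\lambda\leq\tau\leq2\lambda\}$, of size proportional to $\lambda$. Then $\|\chi b_\tau-b_\tau\|_2=o(N)$.

For $\|g\|_{C^1}\lesssim1$, let $\Lambda_g(x_1)$ be the self-adjoint part of the operator on $L^2(\T^{d-1})$ with symbol
$$\chi_1(\xi'/\lambda)(\tau^2e^{-2g(x)}-|\xi'|^2)^{1/2}.$$
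Here $\chi_1$ has small support, and equals $1$ near the projection of $\supp\chi$. Symbols that are Lipschitz in $x$, and smooth and compactly supported in $\xi/\lambda$ or $\xi'/\lambda$, obey the product and adjoint rules with relative error $O(1/\lambda)$. This follows by separating variables with a Fourier series, and applying Schur's test to the commutators. On $\supp\chi$, the principal symbol of $\mathcal L_g-\tau^2$ is that of $D_1-\Lambda_g$, times a positive factor of size $\lambda$. Hence, for every $u$,
\begin{equation}\label{eq:factor}
\lambda^{-1}\|(\mathcal L_g-\tau^2)\chi u\|_2+\|u\|_2\sim\|(D_1-\Lambda_g)\chi u\|_2+\|u\|_2.
\end{equation}
In the same way, $\|[\chi,\Lambda_g]\|\lesssim1$ and $\|[\chi,\mathcal L_g]b_\tau\|_2\lesssim\lambda N$.

Take $g=G^\flat+h$. By Taylor's formula, whenever \eqref{eq:sharpsmall} holds,
\begin{equation}\label{eq:linear}
\Lambda_{g+G^\sharp}=\Lambda_g+V+O(\lambda\mu^{-2}),\qquad V=\tfrac12(G^\sharp Z+Z^*G^\sharp).
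\end{equation}
Here $\lambda\mu^{-2}=T_1\leq1$, and the operators $Z(x_1)$ have norm $O(\lambda)$ and do not depend on $G^\sharp$. Let $S_\theta(x_1,x_1')$ be the unitary propagator of $D_1-\Lambda_g-\sqrt\theta\,V$, and let $V_n=\frac12(e_nZ+Z^*e_n)$. For $x_1'<x_1$, Gaussian integration by parts gives
$$
\frac d{d\theta}\E S_\theta(x_1,x_1')=-\E\iint\limits_{x_1'<t'<t<x_1}S_\theta(x_1,t)\sum_nv_nV_n(t)S_\theta(t,t')V_n(t')\,S_\theta(t',x_1')\,dt'\,dt.
$$
For any operator $S$ on $L^2(\T^{d-1})$, we have
$$
\sum_nv_ne_n(t,\cdot)Se_n(t',\cdot)=\sum_{n'}\check v_{n'}(t-t')\,e^{in'\cdot x'}Se^{-in'\cdot x'},\qquad\check v_{n'}(t)=\sum_{n_1}v_{(n_1,n')}e^{in_1t}.
$$
Let $m=\mu+|n'|$. The sequence $n_1\mapsto v_n$ has $\ell^2$ norm $O(m^{-2r-d+1/2})$, and its first difference has $\ell^2$ norm $O(m^{-2r-d-1/2})$. By Plancherel's theorem and the Cauchy--Schwarz inequality, $\|\check v_{n'}\|_{L^1(\T)}\lesssim m^{-2r-d}$. The sum of these bounds over $n'$ is $O(\mu^{-2r-1})$. For $x_1-x_1'\lesssim T$, \eqref{eq:scales} now gives $\|\E S_1-S_0\|\lesssim\varepsilon^5$. By unitarity,
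\begin{equation}\label{eq:mean}
\E\|(S_1-S_0)f\|_2^2=2\operatorname{Re}\langle(S_0-\E S_1)f,S_0f\rangle\lesssim\varepsilon^5\|f\|_2^2.
\end{equation}

Let $\zeta_1=\zeta_1(x_1/T)$ be a cut-off supported in $|x_1|\leq CT$, and equal to $1$ on $\supp b_\tau$. By Lemma \ref{lem:beam} and \eqref{eq:factor}, the function $f=(D_1-\Lambda_g)(\zeta_1\chi b_\tau)$ satisfies $\|f\|_2\lesssim N/T$. Define
$$
u_\tau=\chi\Big(i\zeta_1\int_{-CT}^{x_1}S_1(x_1,t)f(t)\,dt\Big).
$$
With $S_0$ in place of $S_1$, this formula gives $\chi\zeta_1^2\chi b_\tau$, which is within $o(N)$ of $b_\tau$. So \eqref{eq:mean} yields the first assertion. By unitarity, the function inside the parentheses has norm $O(N)$, and its image under $D_1-\Lambda_g-V$ has norm $O(N/T)$. The second assertion now follows from \eqref{eq:linear}, the commutator bound, and \eqref{eq:factor} for $g+G^\sharp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
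Fix a non-zero $\psi\geq0$ in $C_c^\infty(1,2)$, and set
$$
u(t)=\frac1{\lambda^{1/2}N}\int e^{-it\tau}\psi(\tau/\lambda)u_\tau\,d\tau.
$$
Define $b(t)$ in the same way from $b_\tau$, and let
$$
\Omega=\{(t,x):0\leq t\leq T/4,\ |s-t|\leq(10\lambda)^{-1},\ |y|\leq\ell/\sqrt R\}.
$$
Since $\tau_0$ does not depend on $\tau$, we have $|b|\sim\lambda^{1/2}/N$ on $\Omega$. Also $|\Omega|\sim N^2/\lambda$, so that $\|b\|_{L^2(\Omega)}\sim\|b\|_{L^2(\R\times\T^d)}\sim1$.

Write $\mathcal L=\mathcal L_{G+h}$. We use Lemma \ref{lem:survive}, Plancherel's theorem in $t$, and Chebyshev's inequality. Outside $\mathcal G^c$ and an event of probability $O(\varepsilon^3)+o(1)$, they give
$$
\|u-b\|_{L^2(\R\times\T^d)}\leq\varepsilon,\qquad\|(\partial_t+i\sqrt{\mathcal L})u\|_{L^2(\R\times\T^d)}\lesssim1/T.
$$
The function $u'=1_{[0,4\lambda]}(\sqrt{\mathcal L})u$ then differs from $u$ by $O(1/(\lambda T))$ in $L^2$, so $\|u'\|_{L^2(\Omega)}\gtrsim1$. Suppose that $G+h\in\mathcal E$. Duhamel's formula, started at a time in $[0,T]$ where $\|u'(t)\|_2\lesssim T^{-1/2}$, gives
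$$\|u'\|_{L^q([0,T];L^p)}\lesssim C_*\lambda^\sigma T^{-1/2}.$$
By H\"older's inequality on $\Omega$,
$$
1\lesssim T^{\frac12-\frac1q}\big(\lambda^{-1}(\ell/\sqrt R)^{d-1}\big)^{\frac12-\frac1p}\,C_*\lambda^\sigma T^{-\frac12}=C_*R^{-1/q}.
$$
The equality uses $\ell^2=T/\lambda$ and $\frac1q=\frac{d-1}2(\frac12-\frac1p)$. This is false for large $R$. With \eqref{eq:good}, we obtain
\begin{equation}\label{eq:shifted}
\limsup_{\mu\to\infty}\Prob(G+h\in\mathcal E)\leq C/K+C_K\varepsilon^{3/2}.
\end{equation}

It remains to remove $h$. Up to constants depending on $K$, $R$ and $\varepsilon$, the function $h$ has size $(\mu T_1)^{-2}$, its support has measure $T_1\mu^{1-d}$, and each of its first $d+8$ derivatives costs a factor $\mu$. The square of its Cameron--Martin norm with respect to $G^\sharp$ is therefore at most
$$
C\|(\mu+|D|)^{r+d/2}h\|_2^2\leq C_{K,R,\varepsilon}\,\mu^{2r-3}T_1^{-3},
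$$
which is independent of $\mu$ by \eqref{eq:scales}. We apply the Cameron--Martin theorem conditionally on $G^\flat$. It shows that the law of $G+h$ has a density with respect to the law of $G$, and that this density is bounded in $L^2$ uniformly in $\mu$.

Now approximate $1_{\mathcal E}$, in $L^2$ of the law of $G$, by bounded Lipschitz functions on $C^1(\T^d)$. Since $\|h\|_{C^1}\to0$, it follows that $\Prob(G+h\in\mathcal E)\to\Prob(G\in\mathcal E)$. Letting $\varepsilon\to0$ and then $K\to\infty$ in \eqref{eq:shifted}, we find $\Prob(G\in\mathcal E)=0$.

This holds for every integer $C_*$, and along a sequence of sharp pairs with $q\to\infty$. If \eqref{eq:Str} held for one sharp pair with $q<\infty$, interpolation with the energy estimate would give it for all sharp pairs with larger $q$. The theorem follows.
\end{proof}

\end{document}
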